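\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Compressible fluid limits for weak solutions]{Compressible Euler and Navier--Stokes limits for weak solutions of the Boltzmann equation and the ellipsoidal BGK model}
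\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The compressible fluid equations have been derived from the Boltzmann equation for regular solutions. For weak solutions, the relative entropy method meets a cubic velocity moment which the entropy does not control. In this paper, we fix an arbitrary smooth solution of the full compressible Euler system on the three dimensional torus. We consider kinetic initial data whose entropy relative to its local Maxwellian is at most $\e^{3+\alpha}$, where $\e$ is the Knudsen number and $\alpha>0$. We prove that every DiPerna--Lions solution of the hard sphere Boltzmann equation with such data, in the class of Lions and Masmoudi, converges to the Euler solution and agrees with the compressible Navier--Stokes--Fourier solution up to $o(\e)$. No bound is assumed on the density, the temperature or the higher moments of the kinetic solution. The same result holds for the ellipsoidal BGK model, with Prandtl number $1/(1-\nu)$. The proof uses a modified relative entropy with no cubic term, whose error is absorbed by compensated integrability.
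\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A monatomic rarefied gas with Knudsen number $\e$ is described by a distribution function $F(x,v,t)\geq0$ on $\mathbb T^3_x\times\mathbb R^3_v$, which solves
\begin{equation}\label{kin}
\partial_tF+v\cdot\nabla_xF=\frac1\e\,\cC(F),\qquad F(x,v,0)=F_0(x,v).
\end{equation}
We consider two operators $\cC$. The first is the Boltzmann operator for hard spheres:
\begin{gather*}
\cC(F)=\int_{\mathbb R^3\times\mathbb S^2}|v-v_*|\,(F'F'_*-FF_*)\,dv_*d\sigma,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,
\end{gather*}
where $d\sigma$ is the uniform probability measure. The second is the relaxation operator of Holway's ellipsoidal BGK model (ES-BGK model) \cite{Hol}. With the macroscopic fields
\[
\rho=\int F\,dv,\quad \rho U=\int vF\,dv,\quad \rho\Theta=\int(v-U)\otimes(v-U)F\,dv,\quad 3T=\tr\Theta,
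\]
and $\mathcal T_\nu=(1-\nu)T\,Id+\nu\Theta$, it reads
\[
\cC(F)=A_\nu\big(\mathcal M_\nu(F)-F\big),\qquad
\mathcal M_\nu(F)=\frac{\rho}{\sqrt{\det(2\pi\mathcal T_\nu)}}\,e^{-\frac12(v-U)^\top\mathcal T_\nu^{-1}(v-U)} .
\]
We take
\[
-\frac12<\nu<1,\qquad A_\nu=\frac{\rho^{\eta}T^{\omega}}{1-\nu},\qquad 0\leq\omega\leq\eta\leq1 .
\]
This covers the constant collision frequency and the frequency $\rho T/(1-\nu)$ of \cite{Yun}. The classical BGK model is the case $\nu=0$.

Both operators conserve mass, momentum and energy, and their entropy production $D(F)=-\int\cC(F)\log F\,dv$ is non-negative. For both, the Chapman--Enskog expansion leads formally to the compressible Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\begin{split}
&\partial_t\rho+\dv(\rho U)=0,\\
&\rho(\partial_t+U\cdot\nabla)U+\nabla(\rho T)=\e\dv(\mu\Sigma),\\
&\tfrac32\rho(\partial_t+U\cdot\nabla)T+\rho T\dv U=\e\dv(\kappa\nabla T)+\tfrac\e2\mu|\Sigma|^2,
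\end{split}
\end{equation}
where $\Sigma=\nabla U+\nabla U^\top-\frac23(\dv U)Id$. The case $\e=0$ is the compressible Euler system. For the ES-BGK model, $\mu=\rho^{1-\eta}T^{1-\omega}$ and $\kappa=\frac52(1-\nu)\mu$. The Prandtl number is then $1/(1-\nu)$, and the freedom to adjust it is the reason for which the model was introduced.

In this paper, we prove that weak solutions of \eqref{kin} follow \eqref{NSF}. The fluid solution is smooth, but its Mach number and its temperature variation are arbitrary. The kinetic solution has only finite mass, energy and entropy.

There are two difficulties. The first is well known. If one differentiates the entropy of $F$ relative to a local Maxwellian with temperature $T^0(x,t)$, one finds the term $\iint\nabla(1/T^0)\cdot v|v|^2F$, which may be infinite for a weak solution. We remove it by changing the functional. Let $\bar F$ be an approximate solution and $h(a|b)=a\log(a/b)-a+b$. We use
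\begin{equation}\label{idea}
h(F|\bar F)+(\Gamma-1)\,h\big(\max\{F,\lambda\}\,\big|\,\lambda\big),
\end{equation}
where the threshold $\lambda\gg\bar F$ is chosen so that $\bar F\lambda^{\Gamma-1}$ is a \emph{global} Maxwellian. Above the threshold, the derivative of \eqref{idea} in $F$ does not depend on $(x,t)$. Free transport therefore sees only $\min\{F,\lambda\}$, which has Gaussian decay.

The second difficulty is that collisions can increase \eqref{idea}, and this error comes with the factor $1/\e$. We show that at each point $(x,t)$ it is bounded by a fraction of the dissipation plus $(\det S)^{1/3}$. Here $S$ is a non-negative $4\times4$ tensor which measures the deviation of $F$ from $\bar F$ (Theorem \ref{point}). The same quantities bound the space-time divergence of $S$. Serre's compensated integrability then shows that the total error is essentially of size $\e^{-1}H^{4/3}$, where $H$ is the relative entropy. This is smaller than $H$ when $H\ll\e^3$.

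\medskip
For regular solutions, the compressible Euler limit goes back to Nishida \cite{Nis} and Caflisch \cite{Caf}; see also \cite{GJJ,Lac}. The Navier--Stokes approximation was justified in \cite{DL21,KMN}. Global weak solutions of the Boltzmann equation were constructed by DiPerna and Lions \cite{DPL}, and the study of their fluid limits was started by Bardos, Golse and Levermore \cite{BGL}. It has led to the incompressible and acoustic limits \cite{GSR,JLM,LM}; see \cite{SR03} for the BGK model. In all these regimes, the solution tends to a global Maxwellian. The compressible Euler limit is discussed as an open problem in \cite[Chapter 6]{SR09}. Berthelin and Vasseur \cite{BV} treated a kinetic model for isentropic flow, and Alves \cite{Alv} recently obtained the limit for the BGK model under a priori bounds on the solution. The weak-strong stability estimate of Lions \cite{Lio} has a Gronwall constant of order $1/\e$ in the present scaling, so it allows only exponentially small perturbations.

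For the ES-BGK model, the $H$-theorem is due to \cite{ALPP}. Yun constructed global classical solutions near a global Maxwellian \cite{Yun}, and solutions with large data for the constant frequency \cite{Yun2}. Bounded data of large amplitude, close to a global Maxwellian in an integral sense, were treated at fixed Knudsen number in \cite{BKLY,DHWY,DWY}. These works propagate a pointwise bound, which is not available to us. Recent preprints show that renormalized solutions for hard spheres need not be unique \cite{OAI}, and that smooth solutions can blow up for very hard potentials \cite{JSWZZ}.

We borrow several ideas. The relative entropy method is due to Dafermos \cite{Daf} and Yau \cite{Yau}. The use of $\sqrt{F/\bar F}-1$ as fluctuation follows Golse and Saint-Raymond \cite{GSR}, and the comparison of gain and loss terms through the entropy production follows \cite{DPL}. Compensated integrability is due to Serre \cite{Ser18,Ser19}, who applied it to the full mass-momentum tensor of kinetic equations. To our knowledge, the functional \eqref{idea} and Theorem \ref{point} are new.

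\medskip
The following notation is used throughout.
\begin{itemize}
\item $\jv=(1+|v|^2)^{1/2}$, $V=(1,v)\in\mathbb R^4$ and $\Dt=\partial_t+v\cdot\nabla_x$.
\item $H(F|G)=\iint h(F|G)\,dxdv$. We often use $h(a|b)\geq(\sqrt a-\sqrt b)^2$ and Young's inequality $sa\leq h(a|b)+b(e^s-1)$, $s\in\mathbb R$.
\item An integral with no indicated measure is taken in $v$. A function of $v$ is \emph{microscopic} if its moments against $1,v,|v|^2$ vanish.
\item $d\Lambda=|v-v_*|\,d\sigma dv_*dv$ and $\Delta\psi=\psi+\psi_*-\psi'-\psi'_*$. The angle between $\sigma$ and $v-v_*$ is $\vartheta$.
\end{itemize}

\subsection{Main results}
\begin{definition}\label{def}
A \emph{weak solution} of \eqref{kin} on $[0,t_1]$ is a function $F\geq0$ with $F(\jv^2+|\log F|)\in L^\infty_tL^1_{x,v}$ and the following properties.
\begin{enumerate}
\item On almost every line $t\mapsto(x+tv,v,t)$, the gain and loss parts of $\cC(F)$ are integrable and \eqref{kin} holds in integral form.
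\item There is a bounded family $\mathbf W(t)$ of measures on $\mathbb T^3$, with values in the non-negative symmetric matrices, such that
\[
\partial_t\int F+\dv\int vF=0,\qquad \partial_t\int vF+\dv\Big(\int v\otimes vF+\mathbf W\Big)=0 .
\]
\item For almost every $t$, we have $\iint F(t)=\iint F_0$ and
\begin{gather*}
\iint|v|^2F(t)+\int_{\mathbb T^3}\tr\mathbf W(t)\leq\iint|v|^2F_0,\\
\iint F\log F(t)+\frac1\e\int_0^t\!\!\int_{\mathbb T^3}D(F)\leq\iint F_0\log F_0 .
\end{gather*}
\end{enumerate}
\end{definition}
For hard spheres, these are the renormalized solutions of \cite{DPL} with the defect measure of Lions and Masmoudi \cite{LM}. They exist globally for every $F_0\geq 0$ with finite mass, energy and entropy.

Let $(\rho^0,U^0,T^0)$ be a $C^\infty$ solution of the Euler system on $\mathbb T^3\times[0,t_*]$ with $\rho^0,T^0>0$. Let $(\rho^\e,U^\e,T^\e)$ solve \eqref{NSF} with the same initial value. By the classical energy estimates for symmetric hyperbolic-parabolic systems \cite{Kaw}, this solution exists on $[0,t_*]$ for small $\e$, and differs from the Euler solution by $O(\e)$ in every $C^k$. For $\e\geq0$ we set
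\[
M^\e=\frac{\rho^\e}{(2\pi T^\e)^{3/2}}\,e^{-\frac{|v-U^\e|^2}{2T^\e}} .
\]
We denote by $F_1$ the first Chapman--Enskog correction, defined in \eqref{CE}.

\begin{theorem}\label{main}
Let $\cC$ be the hard sphere operator or the ES-BGK operator, and let $0<\alpha\leq1$. There are $\e_0,c,C>0$, depending only on $\cC$, $\alpha$ and the Euler solution, with the following property. Suppose that $0<\e\leq\e_0$ and
\[
H_0:=H\big(F_0\,|\,M^0(0)\big)\leq\e^{3+\alpha}.
\]
Then every weak solution of \eqref{kin} on $[0,t_1]$, $t_1\leq t_*$, satisfies the following for almost every $t$.
\begin{enumerate}
\item It converges to the Euler solution:
\[
H\big(F(t)\,|\,M^0(t)\big)\leq C\e^2 .
\]
\item Its macroscopic fields follow the Navier--Stokes--Fourier system:
\[
\Big\|\int(1,v,|v|^2)(F-M^\e)(t)\,dv\Big\|_{L^1(\mathbb T^3)}\leq C\big(\sqrt{H_0}+\e^2\big).
\]
\item The Chapman--Enskog expansion holds after an initial layer:
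\[
\iint\jv^2|F-M^\e-\e F_1|(t)\,dxdv\leq C\big(\sqrt{H_0}+\e^2+\e e^{-ct/\e}\big).
\]
\item The defect measure satisfies $\int_{\mathbb T^3}\tr\mathbf W(t)\leq C(H_0+\e^4)$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) Viscosity and heat conduction act at order $\e$, and the error in (2) is $o(\e)$. Thus (2) detects the transport coefficients, and in particular the Prandtl number.

(b) The data need not be regular or bounded. For example, one may add to $M^0(0)$ any $f\geq0$ with $\iint f(\jv^2+\log_+f)\leq c\,\e^{3+\alpha}$. The density may then be unbounded in every open set, and all moments of order above two may be infinite.

(c) We do not settle the problem when $H_0$ tends to zero without a rate. The quantity $\e^3$ is the volume of a cube whose side is one mean free path. It is the scaling limit of our method, and we do not know whether it is optimal.

(d) For the ES-BGK model with a non-constant frequency, we do not prove that weak solutions exist for all such data. The theorem applies as long as a solution exists. For hard spheres it applies with $t_1=t_*$.
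\end{remark}

Section 2 introduces the approximate solution, the modified entropy and the tensor $S$, and states the pointwise inequality on which the proof rests. We prove this inequality for hard spheres in Section 3, and for the ES-BGK model in Section 4. Section 5 contains the proof of Theorem \ref{main}.

\section{Expansion around the fluid solution}
We write $M=M^\e$. Fix $\beta,\beta'>0$ such that $c_0e^{-\beta'|v|^2}\leq M\leq C_0e^{-2\beta|v|^2}$, and put
\[
\gamma=e^{-\beta|v|^2/2},\qquad \varpi=e^{\beta|v|^2/16},\qquad R^2=\frac{64}\beta\log\frac1\e,\qquad \ell=\e^{-\alpha/16}.
\]
Three parameters will be chosen in this order: $K$ large, $\rho_*$ large and $m_*$ small. After that, $\e$ is taken small. Constants $c_0,C_0$ are independent of all four, $C_K$ may depend on $K$, and $c,C$ may depend on $K,\rho_*,m_*$. We write $o(1)$ for a quantity which tends to zero with $m_*$ and $\e$, uniformly in $F,x,t$, when $K$ and $\rho_*$ are fixed. Note that
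\begin{equation}\label{tail}
R^2\leq C_0\ell,\qquad \int_{|v|>R}e^{\beta|v|^2/4}\gamma\leq C_0\e^5 .
\end{equation}

\begin{lemma}\label{approx}
There is a function $\bar F$, smooth in $(x,t)$, such that $\Dt\bar F=\e^{-1}\cC(\bar F)+\mathcal R$ and
\begin{gather}
\e^{-1}|\bar F-M|+|\Dt\bar F|\leq C_0\min\{\ell,\varpi\}M\quad\text{for }|v|\leq R,\qquad \bar F=M\quad\text{for }|v|>R,\label{A1}\\
|\cC(\bar F)|\leq C_0\e\jv\varpi M,\qquad |\mathcal R|\leq C_0(\e^2+\e e^{-c_0t/\e})\jv\varpi M,\label{A2}\\
|\bar F-M-\e F_1|\leq C_0(\e^2+\e e^{-c_0t/\e})\varpi M.\label{A3}
\end{gather}
Moreover, $|\bar F-M|\leq C_0\e^2\varpi M$ at $t=0$, and $\int(1,v,|v|^2)(\bar F-M)=O(\e^3)$.
\end{lemma}
\begin{proof}
This is the usual expansion with an initial layer \cite{Caf,Lac}. For small $\delta>0$, let $\mathcal X_\delta$ be the space with norm $\sup_v|f|M^{\delta-1}$. Near $M$, the map $\cC$ is smooth from $\mathcal X_\delta$ to $\jv\mathcal X_\delta$. We write $\cC(M+f)=Lf+\cC_2(f,f)+O(f^3)$.

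The semigroup $e^{\tau L}$ decays exponentially on the microscopic functions of $\mathcal X_\delta$. For the ES-BGK model, $L$ is diagonalizable there, with eigenvalues $-A_\nu$ and $-(1-\nu)A_\nu$ \cite[Section 2]{Yun}. For hard spheres, Grad's kernel estimate (\cite{Gra}, \cite[Lemma 3]{Guo}) bounds the integral part of $Lf$ in $\mathcal X_\delta$ by $s\|f\|_{\mathcal X_\delta}+C_s\|f\|_{L^2(1/M)}$, for any $s>0$. The decay then follows from the spectral gap in $L^2(1/M)$ and Duhamel's formula.

Let $\mathsf P$ be the projection onto $\mathrm{span}\{M,vM,|v|^2M\}$ along the microscopic functions. Define
\begin{equation}\label{CE}
\begin{split}
F_1&=L^{-1}(I-\mathsf P)\Dt M,\qquad F_I=-e^{tL/\e}F_1,\\
F_2&=L^{-1}\big\{(I-\mathsf P)\Dt F_1-\cC_2(F_1,F_1)\big\},
\end{split}
\end{equation}
where $L$ and $F_1$ are evaluated at $(x,t)$. These functions and the derivatives of $F_1,F_2$ in $(x,t)$ are bounded in every $\mathcal X_\delta$. Both $F_I$ and $\Dt F_I-\e^{-1}LF_I$ are $O(e^{-c_0t/\e})$ there. The system \eqref{NSF} is the equation $\mathsf P\Dt(M+\e F_1)=0$. Hence $\tilde F=M+\e(F_1+F_I)+\e^2F_2$ satisfies
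\[
\Dt\tilde F-\e^{-1}\cC(\tilde F)=O(\e^2+\e e^{-c_0t/\e})\quad\text{in }\mathcal X_\delta .
\]
Set $\bar F=M+(\tilde F-M)\one_{|v|\leq R}$, and choose $\delta$ so that $M^{-\delta}\leq C_0e^{\alpha\beta|v|^2/1024}$. Then $M^{-\delta}\leq C_0\min\{\ell,\varpi\}$ for $|v|\leq R$, and $M^{-\delta}\leq C_0\e^2\varpi$ for $|v|>R$. In particular,
\[
|\bar F-\tilde F|+\e|\Dt(\bar F-\tilde F)|\leq C_0\e^3\varpi M .
\]
All the assertions follow.
\end{proof}
From now on $\e$ is so small that $\frac12M\leq\bar F\leq2M$.

\subsection{The modified relative entropy}
Let $\Gamma=1+2\beta'/\beta$ and $M_K=Ke^{-\beta|v|^2}$. We define $\lambda$ by
\begin{equation}\label{lam}
\log\bar F+(\Gamma-1)\log\lambda=\Gamma\log M_K .
\end{equation}
Since $\lambda=M_K(M_K/\bar F)^{1/(\Gamma-1)}$, we have for large $K$
\begin{equation}\label{lam2}
4\bar F\leq M_K\leq\lambda\leq C_K\gamma,\qquad \log(\lambda/\bar F)\leq2\log K+C_0\jv^2 .
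\end{equation}
We use the notation
\begin{gather*}
\hat F=\max\{F,\lambda\},\quad \check F=\min\{F,\lambda\},\quad y=F/\bar F,\quad \check y=\check F/\bar F,\quad z=F/\lambda,\\
\hh=\int h(F|\bar F).
\end{gather*}
Two elementary bounds will be needed:
\begin{equation}\label{CK}
\int\jv\varpi|\check F-\bar F|\leq C_K\min\{1,\sqrt{\hh}\},\qquad \int\jv^2|F-\bar F|\leq C_0(\sqrt\hh+\hh).
\end{equation}
The first follows from $|\check F-\bar F|\leq\min\{\lambda,2\sqrt\lambda\,|\sqrt F-\sqrt{\bar F}|\}$. The second follows from $s|F-\bar F|\leq h(F|\bar F)+\bar F(e^s-1-s)$ with $s=\min\{\beta,\sqrt\hh\}\jv^2$.

We now define
\begin{align*}
\cE(t)&=H(F|\bar F)+(\Gamma-1)H(\hat F|\lambda)+\Gamma\beta\int_{\mathbb T^3}\tr\mathbf W,\qquad \cE^*(t)=\esssup_{[0,t]}\cE,\\
\cP&=-\Gamma D(F)+(\Gamma-1)\int\cC(F)\log_+\frac\lambda F-\int\check y\,\cC(\bar F).
\end{align*}
We check that the second term of $\cP$ converges absolutely, also after integration in $(x,t)$. Young's inequality gives
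\begin{align*}
F'F'_*\log_+(\lambda/F)&\leq h(F'F'_*|FF_*)+\lambda F_*,\\
\mathcal M_\nu(F)\log_+(\lambda/F)&\leq h(\mathcal M_\nu(F)|F)+\lambda .
\end{align*}
The terms containing $h$ are controlled by $D(F)$; see \eqref{DES} for the ES-BGK model. It remains to note that $F\log_+(\lambda/F)\leq\lambda$ and $A_\nu\leq C_0(1+\rho+\rho T)$.

\begin{proposition}\label{entropy}
Every weak solution satisfies, for almost every $t$,
\[
\cE(t)\leq\Gamma H\big(F_0|\bar F(0)\big)+\frac1\e\int_0^t\!\!\int_{\mathbb T^3}\cP+C\e^2\sqrt{\cE^*(t)} .
\]
\end{proposition}
\begin{proof}
By \eqref{lam},
\[
h(F|\bar F)+(\Gamma-1)h(\hat F|\lambda)=\Gamma\Big(F\log\frac F{M_K}-F\Big)+\Phi,
\]
where $\Phi=\bar F+(\Gamma-1)\check F\{1+\log(\lambda/\check F)\}$. The first term on the right and the defect measure are handled by Definition \ref{def} (3). For the second, the chain rule along characteristics and \eqref{lam} give
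\[
\Dt\Phi=(\Gamma-1)\log_+(\lambda/F)\,\Dt F+(1-\check y)\Dt\bar F .
\]
To justify this where $F=0$, replace $F$ by $F+s\gamma$ and let $s\to0$, using the integrability shown above. We insert the equations for $F$ and $\bar F$ and integrate. The term $(1-\check y)\mathcal R$ is estimated by \eqref{A2} and \eqref{CK}. At $t=0$ we use $h(\hat F|\lambda)\leq h(F|\bar F)$.
\end{proof}

\subsection{The deviation tensor}
Fix $\Psi\in C^1([0,\infty))$ with $\Psi(y)=|y-1|^3$ on $[0,2]$, $\Psi\geq1$ on $[2,4]$, and $\Psi(y)=y$ on $[4,\infty)$. Define
\[
S=\int V\otimes V\,\bar F\,\Psi(y),\qquad \Xi=(\det S)^{1/3},\qquad \cJ=\Big|\int V\big(1-\Psi'(y)\big)\cC(F)\Big| .
\]
We also set
\[
g=\sqrt y-1,\qquad \Omega=\{v:y>4\},\qquad m=\int\min\{g^2,1\}M .
\]
For a function $f$ of $v$, we write $f^\sharp=f\one_\Omega$, $f^\flat=f-f^\sharp$ and $\|f\|^2=\int f^2M$. Note that $|g^\flat|\leq1$, $\int_\Omega M\leq m$ and $\|g\|^2\leq2\hh$. Furthermore,
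\begin{equation}\label{Psi}
\min\{|g|^3,1\}\leq\Psi(y)\leq C_0g^2,\quad |\Psi'(y)|\leq C_0\min\{g^2,1\},\quad |\Psi-y\Psi'|\leq C_0|g^\flat|^2 .
\end{equation}

\begin{lemma}\label{det}
The following lower bounds hold.
\begin{enumerate}
\item For each $m_0>0$ there is $c(m_0)>0$ such that $m\geq m_0$ implies $\Xi\geq c(m_0)$.
\item If $\phi$ is a polynomial of degree at most two and $\|\phi\|\leq1$, then
\[
\|\phi\|^4\leq C_0\big(\Xi+\|\phi\|^2\|g-\phi\|^2\big).
\]
\item Let $\rho^\sharp$ and $U^\sharp$ be the mass and the mean velocity of $F^\sharp$, and let $P^\sharp=\int(v-U^\sharp)\otimes(v-U^\sharp)F^\sharp$. Then $\Xi^3\geq\rho^\sharp\det P^\sharp$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $M$-measure of $\{|V\cdot e|\leq s\}$ tends to zero with $s$, uniformly over unit vectors $e\in\mathbb R^4$. Suppose that $|g|\geq a$, $a\leq1$, on a set of $M$-measure at least $b$. Then \eqref{Psi} gives $S\geq c(b)a^3Id$, and so $\Xi\geq c(b)a^4$. This proves (1).

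By the equivalence of norms on polynomials, $|\phi|\geq c_0\|\phi\|$ on a set of $M$-measure at least $c_0$. If $\|g-\phi\|/\|\phi\|$ is small enough, Chebyshev's inequality gives the same property for $g$ with smaller constants, so $\Xi\geq c_0\|\phi\|^4$. Otherwise (2) is trivial.

Finally, $S\geq\int V\otimes VF^\sharp$, and the determinant of this matrix is $\rho^\sharp\det P^\sharp$.
\end{proof}

We use Serre's inequality \cite{Ser18,Ser19} in the following form. If $\mathbf A$ is a smooth, compactly supported field of non-negative symmetric $4\times4$ matrices on $\mathbb R^4$, then
\begin{equation}\label{Serre}
\int_{\mathbb R^4}(\det\mathbf A)^{1/3}\leq C_0\|\Div\mathbf A\|_{L^1(\mathbb R^4)}^{4/3}.
\end{equation}

\begin{proposition}\label{CI}
Let $Z(t)=\e^{-1}\int_0^t\int_{\mathbb T^3}\Xi$. For every weak solution, $Z$ is finite and
\[
Z(t)\leq\frac C\e\Big\{\frac1\e\int_0^t\!\!\int_{\mathbb T^3}\cJ+\ell^2\cE^*(t)+\e^5\Big\}^{4/3}.
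\]
\end{proposition}
\begin{proof}
Since $1-\Psi'$ vanishes for $y\geq4$, Young's inequality with $s=\jv$ shows as above that $\cJ$ is integrable. Write $\bar F\Psi(y)=F+\bar F(\Psi(y)-y)$. We use Definition \ref{def} (2) for the first term and the chain rule for the second. With $\mathbf W$ placed in the spatial block, this gives
\[
\Div_{t,x}(S+\mathbf W)=\frac1\e\int V(\Psi'-1)\cC(F)+\int V(\Psi-y\Psi')\Dt\bar F .
\]
By \eqref{tail}, \eqref{A1} and \eqref{Psi}, the right side is at most $\e^{-1}\cJ+C(\ell^2\hh+\e^5)$ in modulus.

We also have $|S|\leq C(R^2\hh+\e^5)$. Indeed, for $|v|\leq R$ we use $\Psi\leq C_0g^2$. For $|v|>R$ and $y\leq e^{\beta|v|^2/4}$ we use \eqref{tail}. In the remaining region, $\jv^2F\leq Ch(F|\bar F)$.

Extend $S+\mathbf W$ periodically in $x$. Multiply it by a spatial cutoff equal to one on a period cell, and by smooth time cutoffs which increase to $\one_{(0,t)}$ and have total variation $2$. We mollify, apply \eqref{Serre}, discard $\mathbf W\geq0$ in the determinant, and conclude by Fatou's lemma.
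\end{proof}

The next theorem closes these two estimates. It concerns a single function of $v$ and does not use the equation.

\begin{theorem}\label{point}
One can choose $K$ so that the following holds for small $\e$. For every $(x,t)$, and every $F(v)\geq0$ for which $\hh$ and $D(F)$ are finite,
\begin{equation}\label{key}
\cP+c\,\ell^{-2}\cJ\leq C\big(\Xi+\e\hh+\e^5\big).
\end{equation}
\end{theorem}

\section{Estimates on the collision operator}
In this section we prove Theorem \ref{point} for hard spheres. We write $X=FF_*$ and $X'=F'F'_*$. The symbols $\bar X,\hat X,Y$ denote the same products for $\bar F,\hat F,y$. With $d=(X-X')\log(X/X')$, we have
\begin{equation}\label{Ark}
D=\frac14\int d\,d\Lambda,\qquad X\leq2X'+3d,\qquad X'\leq2X+3d .
\end{equation}
Since $\log_+(\lambda/F)=\log(\hat F/F)$, the usual symmetrization gives
\begin{equation}\label{Psym}
\cP=-\frac14\int(X-X')\Big\{\log\frac X{X'}+(\Gamma-1)\log\frac{\hat X}{\hat X'}\Big\}d\Lambda-\int\check y\,\cC(\bar F).
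\end{equation}

\subsection{Trilinear estimates}
For non-negative functions, define
\[
\cB(f_1,f_2,f_3)=\int\sqrt{\gamma_*f_1f_2'f_{3*}'}\,d\Lambda,\qquad \cY=\int\min\big\{\gamma_*F,\sqrt{\gamma_*FX'}\big\}d\Lambda .
\]
The integral of $\sqrt\gamma$ over any sphere is bounded by a fixed constant. Therefore
\begin{equation}\label{sphere}
|v-v_*|^2\int\sqrt{\gamma(v'_*)}\,d\sigma\leq C_0 .
\end{equation}

\begin{lemma}\label{tri}
If $f_2$ vanishes outside a set $E$, then
\[
\cB(f_1,f_2,f_3)\leq C_0\min\{1,|E|^{1/4}\}\big(\|f_1\|_{L^1}\|f_2\|_{L^1}\|f_3\|_{L^1}\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality, $\cB^2$ is at most
\[
\int f_1\sqrt{\gamma_*}\,\one_E(v')\,d\sigma dv_*dv\ \int|v-v_*|^2\sqrt{\gamma_*}\,f_2'f'_{3*}\,d\sigma dv_*dv .
\]
Exchanging primed and unprimed variables and using \eqref{sphere}, we bound the second factor by $C_0\|f_2\|_{L^1}\|f_3\|_{L^1}$. In the first factor, the region $1-\cos\vartheta\leq s$ contributes at most $C_0s\|f_1\|_{L^1}$. Outside this region, $v_*\mapsto v'$ is injective with Jacobian $(1-\cos\vartheta)/8$, so the contribution is at most $C_0s^{-1}|E|\|f_1\|_{L^1}$. We take $s=\min\{2,|E|^{1/2}\}$.
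\end{proof}

\begin{lemma}\label{far}
We have $\cP\leq-D+C_K(1+\cY)$ and $\cJ\leq C_0(D+\cY)$.
\end{lemma}
\begin{proof}
The last term of \eqref{Psym} is at most $C_K\e$. It remains to bound the negative part of $(X-X')\log(\hat X/\hat X')$. By symmetry we may assume $X'<X\leq\hat X<\hat X'$. Then this negative part is at most
\[
X\log(\hat X'/X)\leq\sqrt{X\hat X'}=\min\big\{\hat X',\sqrt{X\hat X'}\big\}.
\]
Since $\hat X'\neq X'$, the number $\hat X'$ equals $\lambda'_*F'$, $\lambda'F'_*$ or $\lambda'\lambda'_*$. The first estimate now follows from $\lambda\leq C_K\gamma$.

For the second, we distinguish whether $|\log(X/X')|$ exceeds $\jv$ or not, and find
\[
\jv|X-X'|\leq d+\jv e^{\jv}\min\{X,\sqrt{XX'}\}.
\]
Where $1-\Psi'(y)\neq0$ we have $F\leq8M$. There the last term is at most $C_0\min\{\gamma F_*,\sqrt{\gamma F_*X'}\}$.
\end{proof}

We measure the spread of $F$ around its mean velocity by
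\[
w=\frac1\rho\int|v-U|F,\qquad \tau(r)=\int_{|v-U|>r}|v-U|F .
\]
Note that $\tau(0)=\rho w$ and $\rho^2w\leq\int X\,d\Lambda\leq2\rho^2w$.

\begin{lemma}\label{Ylem}
For every $r\geq0$, we have $\cY\leq C_0\big(\rho r^2+\sqrt\rho\,\tau(r)\big)$.
\end{lemma}
\begin{proof}
Let $s=|v-v'|=|v-v_*|\sin\frac\vartheta2$ and $s_*=|v-v'_*|=|v-v_*|\cos\frac\vartheta2$. The $\sigma$-measure of $\{\min\{s,s_*\}\leq2r\}$ is at most $8r^2/|v-v_*|^2$. Using the bound $\gamma_*F$, we see that this region contributes at most $C_0\rho r^2$.

In the remaining region, the points $v,v',v'_*$ are at mutual distances larger than $2r$. The two which are farther from $U$ therefore lie outside the closed ball of radius $r$ about $U$. We use the bound $\sqrt{\gamma_*FX'}$ and the Cauchy--Schwarz inequality for $d\sigma dv_*dv$. The integrals below are restricted to the region under consideration.

If $v$ is the point nearest to $U$, then $ss_*\leq4|v'-U||v'_*-U|$. Since $1/\sin\vartheta$ is integrable on $\mathbb S^2$, \eqref{sphere} bounds the square of the contribution by
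\[
\int\frac{F\sqrt{\gamma_*}}{ss_*}\ \int|v-v_*|^2\sqrt{\gamma_*}\,ss_*X'\leq C_0\rho\,\tau(r)^2 .
\]
If $v'$ is the nearest point, then $s\leq2|v-U|$ and $|v'-v'_*|\leq2|v'_*-U|$. The square of the contribution is at most
\[
\int F\gamma_*s\ \int\frac{|v-v_*|^2}{s}X'\leq C_0\tau(r)\cdot\rho\,\tau(r).
\]
The case of $v'_*$ is symmetric.
\end{proof}

\subsection{Large density}
\begin{lemma}\label{dense}
If $\rho$ exceeds a constant independent of $K$, then
\[
1+\cY\leq C_0\big(\Xi+D/\sqrt\rho\big).
\]
\end{lemma}
\begin{proof}
Let $r=\rho^{1/6}w$ and $I=\int F^\flat F_*\,d\Lambda$.

(i) \emph{The tail of $F$.} For $s\geq16w$, consider the collisions with
\[
|v-U|>s,\qquad |v_*-U|\leq s/8,\qquad |\cos\vartheta|\leq1/2 .
\]
By Markov's inequality, the integral of $X$ over this set is at least $c_0\rho\tau(s)$. On this set, $v'$ and $v'_*$ are at distance at least $|v-v_*|/2$ from $v_*$, hence at distance more than $s/4$ from $U$. The integral of $X'$ over it is thus at most $2\tau(s/4)\cdot4\rho w/s$. By \eqref{Ark},
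\[
\tau(s)\leq C_0\frac ws\,\tau(s/4)+C_0\frac D\rho .
\]
For large $\rho$ we may iterate this twelve times, starting from $s=r$. We obtain
\begin{equation}\label{tau}
\rho\,\tau(r)\leq C_0(D+w).
\end{equation}
Since $F^\flat\leq8M$, it follows that
\begin{equation}\label{I}
I\leq\rho\int F^\flat(|v-U|+w)\leq C_0\big(\rho r\min\{r,1\}+D+w\big).
\end{equation}

(ii) We claim that
\begin{equation}\label{claim}
\cY\leq C_0(1+\Xi+D/\sqrt\rho),\qquad I\leq C_0(1+\Xi+D).
\end{equation}
Let $c_1>0$ be a small constant. If $D\geq c_1\rho^2w$, the claim follows from $I\leq2\rho^2w$ and Lemma \ref{Ylem} with radius $0$.

Suppose that $D<c_1\rho^2w$, and let $e\in\mathbb S^2$. We multiply $X'\leq2X+3d$ by $|e\cdot(v-v_*)|/|v-v_*|$ and integrate. Since $\int|e\cdot\sigma|d\sigma=\frac12$, we get
\[
\iint FF_*|e\cdot(v-v_*)|\,dvdv_*\geq\tfrac14\rho^2w-6D .
\]
Replacing $FF_*$ by $F^\sharp F^\sharp_*$ costs at most $2I$. By \eqref{I}, $6D+2I\leq\frac18\rho^2w$ if $c_1$ is small and $\rho$ is large. The Cauchy--Schwarz inequality now gives $P^\sharp\geq c_0\rho w^2Id$. Since $\rho^\sharp\geq\rho/2$, Lemma \ref{det} (3) yields
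\[
\Xi\geq c_0\rho^{4/3}w^2=c_0\rho r^2 .
\]
In particular, $w\leq1+C_0\Xi$. The claim follows from Lemma \ref{Ylem}, \eqref{tau} and \eqref{I}.

(iii) It remains to absorb the constant $1$. We have $F^\flat\geq M/8$ outside a set of $M$-measure at most $4m$. Hence there is a fixed $m_0>0$ such that $m\leq m_0$ implies $I\geq c_0\rho$. In that case, \eqref{claim} gives $1\leq C_0(\Xi+D)/\rho$ for large $\rho$. If $m>m_0$, then $1\leq C_0\Xi$ by Lemma \ref{det} (1).
\end{proof}

\subsection{Distributions close to $M$ in measure}
In this subsection we assume
\begin{equation}\label{near}
\rho\leq\rho_*,\qquad m\leq m_* .
\end{equation}
The set $\Omega$ is then small, but it may carry a mass of order one. Let $\Pi$ be the orthogonal projection of $L^2(M)$ onto $\mathrm{span}\{1,v,|v|^2\}$, and let $\|f\|_+^2=\int\jv f^2M$. Put
\begin{gather*}
p=\|\Pi g\|,\qquad n=\|g-\Pi g\|_+,\qquad N=\int\jv F^\sharp,\\
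\cD=\int(Y-Y')\log\frac Y{Y'}\,MM_*\,d\Lambda .
\end{gather*}
We have $c_0N\leq\|g^\sharp\|_+^2\leq2N$ and $\|g^\sharp\|^2\leq2\rho_*$. By the Cauchy--Schwarz inequality on $\Omega$, both $p$ and $\|g^\flat\|_+$ are $o(1)$. We also have
\begin{equation}\label{sparse}
\int F^\sharp F_*\,d\Lambda\leq C_0(1+\rho_*)N,\qquad \cB(F^\sharp,F^\sharp,F)=o(1)N .
\end{equation}
For the last bound, split the second argument at $|v|=a$. Lemma \ref{tri} gives $C_0\sqrt{\rho_*}\,N\big(a^{-1/2}+|\Omega\cap\{|v|\leq a\}|^{1/4}\big)$. Take $a$ large and then $m_*$ small.

\begin{lemma}\label{gap}
Under \eqref{near}, with $m_*$ small, we have $n^2+N+p^4\leq C_0(\cD+\Xi)$.
\end{lemma}
\begin{proof}
Let $(\cdot,\cdot)$ be the scalar product of $L^2(MM_*d\Lambda)$. The function
\[
q=\sqrt Y-\sqrt{Y'}=\Delta g+gg_*-g'g'_*
\]
satisfies $(q,q)\leq\cD$, and
\[
(\Delta g,\Delta g)=(q,\Delta g)-2(gg_*-g^\sharp g^\sharp_*,\Delta g)-2(g^\sharp g^\sharp_*,\Delta g).
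\]
The norm of $gg_*-g^\sharp g^\sharp_*$ is at most $2\|g^\flat\|_+\|g\|_+$. In the last term, $g+g_*$ is positive where $g^\sharp g^\sharp_*\neq0$, and $g'\leq1+(g^\sharp)'$. Hence, by \eqref{sparse},
\[
-(g^\sharp g^\sharp_*,\Delta g)\leq2\Big(\int\jv g^\sharp M\Big)^2+C_0\cB(F^\sharp,F^\sharp,F^\sharp)=o(1)N .
\]
The coercivity of the linearized operator, $(\Delta g,\Delta g)\geq c_0n^2$ \cite{Gra}, now gives
\[
n^2\leq C_0\cD+C_0\|g^\flat\|_+^2\|g\|_+^2+o(1)N\leq C_0(\cD+p^4)+o(1)(n^2+N).
\]
On $\Omega$ we have $g>1$, and so $g\leq2|g-\Pi g|+4|\Pi g|^2$. Thus $N\leq C_0(n^2+p^4)$. Finally, $p^4\leq C_0\Xi+o(1)n^2$ by Lemma \ref{det} (2). These three inequalities give the result.
\end{proof}

\begin{lemma}\label{nearP}
Under \eqref{near}, we have $\cP\leq-\frac18\cD+\big(C_0K^{-1}+o(1)\big)N+C\e\hh$.
\end{lemma}
\begin{proof}
By \eqref{lam}, the brace in \eqref{Psym} equals $\log(Y/Y')+(\Gamma-1)\Delta\log_+z$. We use the identities
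\begin{gather*}
(X-X')\log(Y/Y')=\bar Xh(Y|Y')+\bar X'h(Y'|Y)+(\bar X-\bar X')(Y-Y'),\\
\int\check y\,\cC(\bar F)=-\frac14\int(\bar X-\bar X')\Delta\check y\,d\Lambda .
\end{gather*}
Since $\bar X,\bar X'\geq\frac12MM_*$ for small $\e$, they give
\begin{align*}
\cP\leq-\frac18\cD&-\frac12\int(\bar X-\bar X')\big\{(\check y-1)(\check y_*-1)+Y-\check y\check y_*\big\}d\Lambda\\
&-\frac{\Gamma-1}4\int(X-X')\Delta\log_+z\,d\Lambda .
\end{align*}
By \eqref{A1}, $|\bar X-\bar X'|\leq C_0\e\min\{\ell,\varpi\varpi_*\}\bar X$. The bilinear term is therefore at most $C\e\hh$, by \eqref{CK}. The term $Y-\check y\check y_*$ vanishes unless $v$ or $v_*$ lies in $\Omega$. By \eqref{sparse} and $\e\ell=o(1)$, it contributes $o(1)N$.

In the last integral we may restrict ourselves to $X>X'$ and $\Delta\log_+z<0$. Then one of $z',z'_*$ exceeds $1$, and by symmetry we assume $z'>1$. In particular, $v'\in\Omega$. Let $b=\lambda\lambda_*/(\lambda'\lambda'_*)$, so that $b=1+O(\e\ell)$. We estimate $X|\Delta\log_+z|$ in three cases.

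If $z'_*>1$, it is at most $X\log_+(bX'/X)\leq|b-1|X'$. The contribution is $o(1)N$.

If $z'_*\leq1$ and $v,v_*\notin\Omega$, it is at most $16\bar Xz'\leq C_0F'M'_*\bar F'/\lambda'$. The contribution is at most $C_0N/K$.

If $z'_*\leq1$ and $v$ or $v_*$ lies in $\Omega$, it is at most
\[
X\sqrt{z'/(zz_*)}=\sqrt{b\,\lambda'_*F'X}.
\]
The contribution is at most $C_K\cB(F^\sharp,F^\sharp,F)=o(1)N$.
\end{proof}

\begin{lemma}\label{nearJ}
Under \eqref{near}, with $m_*$ small, we have $\cJ\leq C\ell(\cD+\Xi+\e\ell\hh+\e^5)$.
\end{lemma}
\begin{proof}
For the part of $\cJ$ with $|v|>R$, we use
\[
\jv Y'\leq2(Y-Y')\log(Y/Y')+\jv e^{\jv}Y
\]
and $y\leq4$. By \eqref{tail}, this part is at most $C\cD+C\e^5(1+N)$.

The other part is the modulus of $\frac14\int(X-X')\Delta\psi\,d\Lambda$, where $\psi=V(1-\Psi'(y))\one_{|v|\leq R}$. Since $\Delta V=0$, \eqref{Psi} gives $|\Delta\psi|\leq C_0R\,\Upsilon$, with
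\[
\Upsilon=\chi+\chi_*+\chi'+\chi'_*,\qquad \chi=\min\{g^2,1\}+\one_{|v|>R}.
\]
Moreover,
\[
|X-X'|\leq C_0MM_*\big\{|\sqrt Y-\sqrt{Y'}|(\sqrt Y+\sqrt{Y'})+\e\ell Y'\big\}.
\]
We have $MM_*Y\leq16MM_*+4(F^\sharp F_*+FF^\sharp_*)$ and $\Upsilon\leq8$. Hence, for $j=1,2$,
\[
\int(Y+Y')\Upsilon^jMM_*\,d\Lambda\leq CN+C\int\jv\chi^jM\leq C(N+n^2+p^{2j}+\e^5).
\]
We conclude by the Cauchy--Schwarz inequality, $p^2\leq2\hh$ and Lemma \ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point} for hard spheres]
The constants $C_0$ in Lemmas \ref{gap} and \ref{nearP} do not depend on $K$ or $\rho_*$. We may therefore fix $K$ so that, for any $\rho_*$ and all small $m_*,\e$, condition \eqref{near} implies
\[
\cP\leq-\tfrac1{16}\cD+C(\Xi+\e\hh).
\]
Together with Lemma \ref{nearJ}, this gives \eqref{key} under \eqref{near}.

Next we fix $\rho_*$ so large that, for $\rho>\rho_*$, Lemmas \ref{far} and \ref{dense} give
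\[
\cP\leq-\tfrac12D+C\Xi,\qquad \cJ\leq C(D+\Xi).
\]
Then we fix $m_*$. In the remaining case $\rho\leq\rho_*$ and $m>m_*$, Lemmas \ref{tri} and \ref{det} (1) give $1+\cY\leq C\leq C\Xi$. The last two bounds then follow again from Lemma \ref{far}.
\end{proof}

\section{Estimates on the relaxation operator}
In this section we prove Theorem \ref{point} for the ES-BGK model. We write $G=\mathcal M_\nu(F)$, $\bar G=\mathcal M_\nu(\bar F)$ and $A=A_\nu$. Two known facts are used. First, $c_0T\,Id\leq\mathcal T_\nu\leq C_0T\,Id$ \cite[Proposition 3.1]{Yun}. Second, $\int G\log G\leq\int F\log F$ \cite{ALPP}, so that
\begin{equation}\label{DES}
D=A\Big\{\int F\log F-\int G\log G+\int h(G|F)\Big\}\geq A\int h(G|F).
\end{equation}
We now let $\cY=A\int\min\{\gamma,\sqrt{\gamma G}\}$.

\begin{lemma}\label{farES}
We have $\cP\leq-D+C_K(\cY+\e)$ and $\cJ\leq C\ell(D+\cY)+C\e^5(1+\hh)$.
\end{lemma}
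\begin{proof}
Where $F<\lambda$,
\[
(G-F)\log\frac\lambda F-h(G|F)\leq G\Big(1+\log\frac\lambda G\Big)\leq\min\{\lambda,2\sqrt{\lambda G}\}.
\]
With \eqref{DES}, this gives the first bound. For the second, let $y\leq4$. If $G>e^{2\jv}F$, then $\jv G\leq h(G|F)$. Otherwise $\jv G\leq C_0\min\{\gamma,\sqrt{\gamma G}\}$. For the loss term, we use $F\leq2h(G|F)+16\min\{F,G\}$ on $|v|\leq R$. On $|v|>R$, we use \eqref{tail} and $A\leq C_0(1+\hh)$.
\end{proof}

\begin{lemma}\label{denseES}
For each $s>0$, if $\rho+\rho T$ is large enough, then $\cY\leq sD+C_0\Xi$.
\end{lemma}
\begin{proof}
The quantity
\[
\theta=\frac1\rho\int\min\{\gamma,\sqrt{\gamma G}\}\leq C_0\min\{\rho^{-1},\rho^{1/4}(\rho T)^{-3/4}\}
\]
tends to zero as $\rho+\rho T\to\infty$. If $\int h(G|F)\geq\rho/32$, then $\cY\leq32\theta D$.

Otherwise, Pinsker's inequality gives $\|F-G\|_{L^1}\leq\rho/4$. Hence
\[
\int\min\{F^\sharp,G\}\geq\tfrac34\rho-C_0\theta\rho\geq\tfrac12\rho .
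\]
The Gaussian $G$ gives mass at most $\rho/4$ to any slab of width $c_0\sqrt T$. Therefore $P^\sharp\geq c_0\rho T\,Id$, and $\Xi\geq c_0\rho^{4/3}T$ by Lemma \ref{det} (3).

On the other hand, $\min\{\gamma,\sqrt{\gamma G}\}\leq G^{1/3}$, so
\[
\cY\leq C_0A\min\{1,\sqrt\rho,\rho^{1/3}T\}.
\]
If $\rho\geq1$, then $A\leq C_0\rho(1+T)$. If $\rho\leq1$, then $\rho T\geq1$ and $A\leq C_0\rho T$. In both cases $\cY\leq C_0\rho^{4/3}T$.
\end{proof}

For the next lemma, let $\varphi=(1,v,(v_iv_j)_{i\leq j})$ and $u=\int\varphi(F-\bar F)$.

\begin{lemma}\label{nearES}
There is $u_*>0$ such that, for large $K$ and small $\e$, \eqref{key} holds whenever $|u|\leq u_*$.
\end{lemma}
\begin{proof}
(i) We first show that
\begin{equation}\label{contr}
|u|^2\leq C_0\hh,\qquad \int h(G|\bar G)\leq\hh+C_0\e\hh .
\end{equation}
For $f_0\in\{M,\bar F\}$, consider the functions $f\geq0$ with $\int\varphi(f-f_0)=u$. Let $I_{f_0}(u)$ be the minimum of $\int h(f|f_0)$ among them. For small $u$ it is attained at $f_0e^{\xi\cdot\varphi}$, where $\xi(u)$ is given by the inverse function theorem. Let $J_{f_0}(u)=\int h(\mathcal M_\nu(f)|\mathcal M_\nu(f_0))$, which depends on $f$ only through $u$.

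These functions are smooth near $0$, they vanish at $0$ together with their gradients, and $I_{f_0}\geq c_0|u|^2$. By \eqref{A1}, they change by $O(\e)$ in $C^2$ when $M$ is replaced by $\bar F$. The entropy inequality of \cite{ALPP} says that $J_M\leq I_M$. Hence $J_{\bar F}\leq I_{\bar F}+C_0\e|u|^2$, and \eqref{contr} follows.

(ii) Write $G=e^{2\phi}\bar G$ and $k=e^\phi-1$. Here $\phi$ is a quadratic polynomial and $p:=\|\phi\|\leq C_0|u|$. For small $u_*$, we have $c_0\leq A\leq C_0$ and
\begin{equation}\label{Gb}
G+Me^{2\phi}\leq C_0e^{-3\beta|v|^2/2},\qquad \|k-\phi\|^2+\int k^4M\leq C_0p^4 .
\end{equation}
Also $|\bar G-\bar F|\leq C_0\e\ell M$ for $|v|\leq R$. The collision frequencies of $F$ and $\bar F$ differ by $O(|u|)$. So \eqref{lam}, \eqref{CK} and \eqref{contr} give
\begin{align*}
\cP&\leq A\int\Big\{(G-F)\big(\log y+(\Gamma-1)\log_+z\big)-(\bar G-\bar F)(\check y-1)\Big\}+C\e\hh\\
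&=A\int\big\{h(G|\bar G)-h(F|\bar F)-\mathsf e\big\}+C\e\hh,
\end{align*}
where
\[
\mathsf e=\bar G\,h(e^{2\phi}|y)-(\bar G-\bar F)(y-\check y)+(\Gamma-1)(F-G)\log_+z .
\]
Where $z\leq1$, we have $\mathsf e\geq\bar G(g-k)^2$. Where $z>1$,
\[
\mathsf e=\bar G\check y+F-\lambda-G(1+\log y-2\phi)+(\Gamma-1)(F-G)\log z .
\]
In this region, \eqref{lam2} and \eqref{Gb} give $G\leq F/2$ and $G(1+\log y-2\phi)\leq F/4$ for large $K$. Since $\bar G\check y\geq\lambda/2$ for $|v|\leq R$, we get
\[
\mathsf e\geq\tfrac14F(1+\log z)-\lambda\one_{|v|>R}.
\]
We also have $M(g-k)^2\leq CF$ in this region. By \eqref{tail} and \eqref{contr}, we conclude that
\begin{equation}\label{PES}
\cP\leq-c\,\cD+C(\e\hh+\e^5),\qquad \cD:=\|g-k\|^2+\int_{z>1}F(1+\log z).
\end{equation}
Lemma \ref{det} (2) and \eqref{Gb} give $p^4\leq C_0(\Xi+\cD)$ when $u_*$ is small.

(iii) We have $\cJ=A|\int V\Psi'(y)(G-F)|$. On $|v|>R$, we distinguish whether $\log z$ exceeds $\jv$ or not, and obtain the bound $C(\cD+\e^5)$. On $|v|\leq R$, we use \eqref{Psi} together with
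\begin{gather*}
|G-F|\leq C_0M\big(|e^{2\phi}-y|+\e\ell e^{2\phi}\big),\\
\min\{g^2,1\}\,\big|(1+k)^2-(1+g)^2\big|\leq C_0\big\{(g-k)^2+k^4\big\}.
\end{gather*}
Since $\int\min\{g^2,1\}e^{2\phi}M\leq C_0(\hh+p^2)\leq C_0\hh$, we find
\[
\cJ\leq C\ell(\cD+p^4+\e\ell\hh+\e^5).
\]
Together with \eqref{PES}, this proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point} for the ES-BGK model]
Fix $u_*$ and $K$ as in Lemma \ref{nearES}. If $\rho+\rho T>\rho_*$ and $\rho_*$ is large, then $\hh\geq1$ by \eqref{CK}, and \eqref{key} follows from Lemmas \ref{farES} and \ref{denseES}. If $\rho+\rho T\leq\rho_*$ and $m>m_*$, then $\cY\leq C\leq C\Xi$ and $\hh\geq m_*/2$, so \eqref{key} follows from Lemma \ref{farES}.

There remains the case $\rho+\rho T\leq\rho_*$, $m\leq m_*$ and $|u|>u_*$. The constants in the rest of the proof do not depend on $m_*$. Since $F\geq M/8$ outside a set of small $M$-measure, we have $\rho\geq c_0$ and $\rho T\geq c_0(1+|U|^2)$. Hence $c\leq A\leq C$ and $G\leq Ce^{-c|v|^2}$. Using $\int\jv^2(G-F)=0$, we find
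\[
c_0u_*-o(1)\leq\int\jv^2F^\sharp=\int_\Omega\jv^2G+\int_{\Omega^c}\jv^2(G-F)\leq o(1)+C\sqrt D .
\]
So $D\geq c$ for small $m_*$, and $\cJ\leq C\ell D+C\e^5\hh$ by Lemma \ref{farES}. Next,
\[
\cP=-D+(\Gamma-1)A\int(G-F)(\log\lambda+\log_+z)+O(\e).
\]
The function $\log\lambda$ is a collision invariant up to $O(\e\ell)$, and
\[
\int G\log_+z\leq C\int_\Omega G\big(\jv^2+\sqrt F\big)=o(1).
\]
Thus $\cP\leq-D+o(1)\leq-D/2$, and \eqref{key} follows.
\end{proof}

\section{Hydrodynamic limit}
We now prove Theorem \ref{main}. Let $E=H_0+\e^4$, so that $E\leq2\e^{3+\alpha}$. We need the elementary inequality
\begin{equation}\label{change}
h(a|b)\leq C_0\Big\{h(a|b')+\frac{(b-b')^2}b\Big\}\qquad\text{if }\ \frac12\leq\frac b{b'}\leq2 .
\end{equation}
It holds because $h(a|b)$ is comparable to $(a-b)^2/b$ for $a\leq8b$, and to $a\log(a/b)$ for $a\geq8b$. Since $M(0)=M^0(0)$, Lemma \ref{approx} and \eqref{change} give $H(F_0|\bar F(0))\leq CE$.

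Inserting Theorem \ref{point} into Proposition \ref{entropy}, we obtain
\[
\cE(t)+\frac c{\e\ell^2}\int_0^t\!\!\int_{\mathbb T^3}\cJ\leq C\Big\{E+Z(t)+\int_0^t\cE(s)\,ds+\e^2\sqrt{\cE^*(t)}\Big\}.
\]
The function $\cE^*$ is finite by Definition \ref{def}. Gronwall's lemma therefore gives
\begin{equation}\label{gron}
\cE^*(t)+\frac1{\e\ell^2}\int_0^t\!\!\int_{\mathbb T^3}\cJ\leq C\big(E+Z(t)\big).
\end{equation}
By Proposition \ref{CI},
\[
Z(t)\leq C\e^{-1}\ell^{8/3}\big(E+Z(t)\big)^{4/3}.
\]
The function $Z$ is continuous and $Z(0)=0$. As long as $Z(t)\leq E$, we have
\[
Z(t)\leq C\e^{-1-\alpha/6}E^{4/3}\leq C\e^{\alpha/6}E\leq E/2
\]
for small $\e$. Hence $Z\leq E$ on $[0,t_1]$, and \eqref{gron} yields
\begin{equation}\label{final}
H\big(F(t)|\bar F(t)\big)+\int_{\mathbb T^3}\tr\mathbf W(t)\leq C(H_0+\e^4)
\end{equation}
for almost every $t$. This contains (4). By \eqref{CK} and \eqref{final},
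\[
\iint\jv^2|F-\bar F|\,dxdv\leq C\big(\sqrt{H_0}+\e^2\big),
\]
so (2) and (3) follow from Lemma \ref{approx}.

Finally, \eqref{A1}, \eqref{change} and \eqref{final} give $H(F|M^\e)\leq C\e^2$, and
\[
H(F|M^0)=H(F|M^\e)+H(M^\e|M^0)+\iint(F-M^\e)\log\frac{M^\e}{M^0}\,dxdv .
\]
The second term is $O(\e^2)$. In the third, the logarithm is a combination of $1,v,|v|^2$ with coefficients $O(\e)$, so this term is $O(\e^2)$ by (2). This proves (1). \qed

\end{document}
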